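\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}

\title{Planar Potts ferromagnets with at most four states\\ have no first-order transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the random-cluster model with cluster weight $1\leq q\leq4$ has a unique infinite-volume measure on every doubly periodic planar graph, for all periodic edge weights. Consequently, the ferromagnetic three- and four-state Potts models on such a graph have no latent heat and no coexistence of order and disorder, and their critical correlation length is infinite. When the weights are equal and the graph has the symmetries of the square lattice, we also deduce that the critical magnetisation vanishes. Earlier results for $q\neq1,2$ required isoradial weights, for which the critical point is explicit. The proof rests on an inequality for Brauer diagrams weighted by their floating components: the covariance of two edges is at most the probability that a single loop visits both.

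{\it Keywords}: Potts model, random-cluster model, phase transition, planar lattices, twisted Brauer monoids.

MSC: 82B20; 60K35, 82B26, 20M20.
\end{abstract}

\section{Introduction}\label{sect:intro}

In 1973, Baxter \cite{Baxter} predicted that the phase transition of the $q$-state Potts model on the square lattice is continuous for $q\leq4$ and of first order for $q>4$. In terms of the associated \emph{random-cluster model} \cite{Grimmett}, which makes sense for real $q$, a first-order transition is a point at which the free and wired infinite-volume measures differ. Continuity for $1\leq q\leq4$ was proved by Duminil-Copin, Sidoravicius and Tassion \cite{DST}, and discontinuity for $q>4$ by Duminil-Copin, Gagnebin, Harel, Manolescu and Tassion \cite{DGHMT}; other proofs appear in \cite{GL,RS}. Duminil-Copin, Li and Manolescu \cite{DLM} extended both results to isoradial graphs with their isoradial weights, a class that includes the triangular and hexagonal lattices.

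The threshold $q=4$ is expected to be the same on all planar lattices. However, each of the proofs above works at an explicitly known critical point, and no such point is available even for the kagome or square-octagon lattice with equal weights. Nor is the answer determined by the dimension and the number of states: Gobron and Merola \cite{GM} showed that the three-state model on $\Z^2$ has a first-order transition for suitable non-planar interactions of finite range. On general planar lattices, the transition is known to be sharp \cite{DRT}. Under symmetry assumptions, Duminil-Copin and Tassion \cite{DT} showed that there are just two possible critical behaviours, but their theorem does not say which occurs. To our knowledge, a first-order transition had been excluded on general lattices only for $q=1$, where there is nothing to prove, and in the Ising case $q=2$ (see, for example, \cite{Raoufi}).

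Here we exclude it for all $1\leq q\leq4$. Our main result, Theorem \ref{thm:main}, says that \emph{the free and wired measures coincide on every doubly periodic planar graph, for all periodic edge weights}. No self-duality, integrability, reflection or rotation is assumed. By \cite{DGHMT,GM}, neither the bound on $q$ nor planarity can be dropped. The absence of latent heat and an infinite critical correlation length follow in the same generality. The further statement that the critical magnetisation vanishes is obtained only under the symmetry assumptions of \cite{DT}.

Our language for diagrams comes from the study of twisted Brauer monoids by Dolinka and East \cite{DE}. They record the number $\tau$ of floating components in a product of diagrams as a separate coordinate. They then examine the effect of a single transposition, according to the blocks on which its two points lie, and compensate for it without altering $\tau$ \cite[Proposition 3.12]{DE}. Our argument has a similar step for the weight $\de^\tau$, where $\de=\sqrt q$. After cutting a diagram at two points, we sort the transpositions according to the components they meet, and correct the weight so that it is unchanged by them. The corrected weights form a quadratic form, which is non-positive on a natural hyperplane when $\de\leq2$.

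Two ideas are borrowed. The successive balancing in Lemma \ref{lem:balance} is adapted from the transport method for counting common bases of two matroids \cite{OpenAI} (see also \cite{CL}), where the required sign comes from the log-concavity of matroid polynomials \cite{ALOV}. Proposition \ref{prop:coex} is a variant of Sheffield's non-coexistence theorem \cite{Sheffield}, and its proof uses the moving box from the treatment of that theorem in \cite{DRT}.

Section \ref{sect:rc} fixes notation and lists the standard facts we use. The new results are in Section \ref{sect:main}. We construct the quadratic form in Section \ref{sect:floating}, and turn it into a covariance inequality in Section \ref{sect:cov}. Section \ref{sect:coex} rules out the coexistence of infinite primal and dual clusters. These results are combined in Section \ref{sect:unique} to prove the main theorem, whose consequences are drawn in Section \ref{sect:app}.

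\section{The random-cluster model}\label{sect:rc}

Fix a real number $q\geq1$. Let $H$ be a finite multigraph with positive edge weights $w=(w_e)$. A \emph{configuration} is a set $\om$ of edges. These edges are \emph{open}, the others are \emph{closed}, and $\om_e$ is the indicator that $e$ is open. The components of $(V(H),\om)$ are called \emph{clusters}, and $k(\om)$ is their number. The \emph{random-cluster measure} is
\[
\phi_H(\om)=\frac{1}{Z_H}\,q^{k(\om)}\prod_{e\in\om}w_e .
\]
If $H$ is a connected plane graph, then $\om^*=\{e^*:e\notin\om\}$ is a configuration on the dual graph $H^*$.

\begin{prop}[{see \cite[Chapter 3 and Section 6.1]{Grimmett}}]\label{prop:finite}
\leavevmode
\begin{itemize}
\item[(i)] Conditioning on the states of some edges gives the random-cluster measure of the graph in which the open ones are contracted and the closed ones deleted. In particular, given all other edges, $e$ is open with probability between $w_e/(q+w_e)$ and $w_e/(1+w_e)$.
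\item[(ii)] Increasing events are non-negatively correlated.
\item[(iii)] Increasing the weights, adding edges or identifying vertices cannot lower the probability of an increasing event.
\item[(iv)] If $H$ is a connected plane graph, then $\om^*$ has law $\phi_{H^*}$ with weights $q/w_e$.
\end{itemize}
\end{prop}

The following well-known observation will be used several times.

\begin{lemma}\label{lem:screen}
Let $X\subseteq V(H)$, and let $U$ be the set of vertices whose clusters are contained in $X$. Given $U$, the configuration on the induced subgraph $H[U]$ has law $\phi_{H[U]}$.
\end{lemma}

\begin{proof}
We have $U=U_0$ if and only if all edges leaving $U_0$ are closed and every vertex of $X\setminus U_0$ is joined to a vertex outside $X$. This event does not involve the edges of $H[U_0]$, so Proposition \ref{prop:finite}(i) applies.
\end{proof}

By a \emph{planar lattice} we mean a connected graph $G$, drawn in the plane with polygonal edges and no crossings, that is invariant under translation by $\Z^2$ and has only finitely many vertices and edges meeting any bounded set. Its faces are bounded, and its dual $G^*$ may also be drawn as a planar lattice. Weights on $G$ are always positive and $\Z^2$-invariant. An event is \emph{local} if it depends on finitely many edges.

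Write $\La_n(z)=z+[-n,n]^2$ and $\La_n=\La_n(0)$, and let $G_n$ be the subgraph induced by the vertices in $\La_n$. The \emph{free} measure on $G_n$ is $\phi_{G_n}$. The \emph{wired} measure is obtained by first identifying all vertices of $G_n$ that have a neighbour outside $G_n$. As $n\to\infty$, the former increases to a measure $\phi^0_w$, and the latter decreases to a measure $\phi^1_w$. Any limit obtained from other boundary conditions lies between these two. The \emph{free energy}
\[
F(w)=\lim_{n\to\infty}(2n)^{-2}\log Z_{G_n}
\]
exists, is unaffected by wiring, and is a convex function of the logarithms of the weights.

\begin{prop}[{see \cite[Chapter 4 and Section 6.1]{Grimmett}}]\label{prop:infinite}
\leavevmode
\begin{itemize}
\item[(i)] The measures $\phi^0_w\leq\phi^1_w$ are $\Z^2$-invariant and ergodic. They are equal if $\phi^0_w(\om_e)=\phi^1_w(\om_e)$ for all $e$.
\item[(ii)] If $\om$ has law $\phi^1_w$ on $G$, then $\om^*$ has law $\phi^0_{q/w}$ on $G^*$.
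\item[(iii)] We have $\phi^0_{tw}=\phi^1_{tw}$ for all but countably many $t>0$.
\end{itemize}
\end{prop}

These facts are stated in \cite{Grimmett} for cubic lattices, but the proofs use only Proposition \ref{prop:finite}, periodicity, and the smallness of the boundary of a box. For instance, (iii) holds wherever the convex function $s\mapsto F(e^sw)$ is differentiable, since the free and wired densities of open edges then both converge to its derivative.

A measure on configurations has \emph{finite energy} if the conditional probability that an edge is open, given all other edges, is bounded away from $0$ and $1$. The next theorem also holds on any planar lattice with its original proof.

\begin{thm}[Burton and Keane \cite{BK}]\label{thm:BK}
Under a $\Z^2$-invariant measure with finite energy, there is almost surely at most one infinite cluster.
\end{thm}

\section{The phase transition}\label{sect:main}

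\subsection{Floating components}\label{sect:floating}

Fix $1\leq\de\leq2$. A \emph{network} consists of \emph{nodes} $1,\ldots,n$, where $n\geq2$, each with four \emph{legs}, and a set of \emph{wires} joining the $4n$ legs in pairs. It need not be planar. A \emph{state} $x=(x_1,\ldots,x_n)$ selects, at each node, one of the three ways to join its legs in pairs by two \emph{strands}. The wires and strands then form disjoint closed curves, called \emph{loops}. We write $\tau(x)$ for their number, and put
\[
W(x)=\de^{\tau(x)}.
\]
In the language of \cite{DE}, take diagrams of rank $0$ in the Brauer monoid $\B_{4n}$, the first with the wires as its lower hooks and the second with the strands as its upper hooks. The loops are the floating components of their product, and changing one $x_v$ inserts a transposition between the two factors.

A node \emph{touches} a curve if one of its strands lies on that curve. We write $u\sim v$ if nodes $u$ and $v$ touch a common loop. Mark a point $r$ in the interior of a wire, immediately next to a leg of node $1$, and call the loop through $r$ the \emph{root loop}. Define
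\[
\rho_v(x)=\begin{cases}
\de&\text{if both strands of $v$ lie on the root loop,}\\
1&\text{if exactly one does,}\\
0&\text{otherwise.}
\end{cases}
\]

Mark a second point $p$ in the interior of a wire, immediately next to a leg of node $2$. There are four choices for $p$, and for now we fix one. Cutting at $r$ and $p$ creates four \emph{ends}, and leaves two paths and some number $\tau'(x)$ of loops. Let $A$ be the path containing the end at $r$ that faces the chosen leg of node $1$, and let $B$ be the other path. Thus node $1$ always touches $A$. Let $I_A$, $I_B$ and $I_{AB}$ be the sets of nodes that touch $A$ but not $B$, $B$ but not $A$, and both, respectively. Put $W'=\de^{\tau'}$. Put $\sigma_v=\de$ if both strands of $v$ lie on the same path, and $\sigma_v=1$ otherwise.

If $r$ and $p$ lie on different loops, then $W=\de^2W'$, and $\rho_v=1$ on $I_{AB}$. If they lie on the same loop, then $W=\de W'$, and $\rho_v=\de$ on $I_{AB}$. In either case,
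\begin{equation}\label{eq:convert}
\de^2W'=W\rho_v\qquad\text{for $v\in I_{AB}$.}
\end{equation}

For a real vector $h=(h_0,h_1,\ldots,h_n)$, put
\[
a=h_0+\sum_{v\in I_A}\sigma_vh_v,\qquad b=\sum_{v\in I_B}\sigma_vh_v,\qquad c=\sum_{v\in I_{AB}}h_v,
\]
and define a quadratic form $Q_x$, with symmetric matrix $K=K(x)$, by
\[
Q_x(h)=W'\big(2ab+2c(a+b)+\de c^2\big)=\sum_{u,v=0}^nK_{uv}h_uh_v .
\]
Explicitly, $K_{00}=0$, and for a node $v$ we have
\[
K_{vv}=\de W'\,\one[v\in I_{AB}]\qquad\text{and}\qquad K_{0v}=W'\sigma_v\,\one[\text{$v$ touches $B$}].
\]
Call distinct nodes $u,v$ \emph{split} if one of them touches $A$ and the other touches $B$. For distinct nodes,
\[
K_{uv}=\begin{cases}
\de W'&\text{if $u,v\in I_{AB}$,}\\
W'\sigma_u\sigma_v&\text{if $u,v$ are split but not both in $I_{AB}$,}\\
0&\text{if $u,v$ are not split.}
\end{cases}
\]
The powers of $\de$ have been chosen to absorb any change in the number of floating components, as we now show.

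\begin{lemma}\label{lem:invariant}
Let $v$ be a node. Then
\begin{itemize}
\item[(i)] $W\rho_v$ does not depend on $x_v$,
\item[(ii)] $K_{uv}$ does not depend on $x_v$, for any $0\leq u<v$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $s$ be the number of loops not touched by $v$. Then $W\rho_v=\de^{s+2}$ if $v$ touches the root loop, and $W\rho_v=0$ otherwise. Neither $s$ nor this alternative depends on $x_v$.

(ii) To \emph{fuse} a node is to glue its two strands together at a point. Let $\kappa(v)$ be the number of components of the cut diagram after fusing $v$, and define $\kappa(u,v)$ similarly. These numbers do not depend on $x_v$. The cut diagram has $\tau'+2$ components. Fusing a node $v$ that touches a path lowers this number by one, unless both strands of $v$ lie on that path.

Suppose first that $u=0$. By the last observation, $K_{0v}=\de^{\kappa(v)-1}\one[\text{$v$ touches $B$}]$. Delete the strands of $v$, and follow the diagram from each of the four ends. The number of ends that lead to $v$ is $0$, $2$ or $4$. Whatever $x_v$ may be, $v$ accordingly touches neither path, only the path with those two ends, or both paths. So the indicator does not depend on $x_v$.

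Now suppose $u\geq1$. If $u,v$ are split, then both touch a path, and so $\de^{\kappa(u,v)}=W'\sigma_u\sigma_v$ unless $u$ and $v$ join the same two distinct components. In that case the two components must be $A$ and $B$, so $u,v\in I_{AB}$ and $\de^{\kappa(u,v)}=\de W'$. Hence
\[
K_{uv}=\de^{\kappa(u,v)}\,\one[\text{$u,v$ are split}].
\]
Delete the strands of both nodes, and again follow the diagram from the four ends. If one end leads to another, then one path is touched by neither node. If all four ends lead to the same node, then the other node touches neither path. In the remaining case, each path is touched by one of $u,v$ and each of $u,v$ touches a path, so the nodes are split. These three cases are defined without reference to $x_v$.
\end{proof}

The next lemma is the only place where we need $\de\leq2$.

\begin{lemma}\label{lem:negative}
If $h_0+\sum_{v=1}^n\rho_v(x)h_v=0$, then $Q_x(h)\leq0$.
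\end{lemma}

\begin{proof}
If $r$ and $p$ lie on different loops, then $A$ is the root loop cut open. The hypothesis reads $a+c=0$, so $Q_x(h)=W'(\de-2)c^2\leq0$. Otherwise, the root loop is made up of $A$ and $B$. The hypothesis then reads $a+b+\de c=0$, so
\[
Q_x(h)=W'(2ab-\de c^2)\leq W'\big(\tfrac12(a+b)^2-\de c^2\big)=\tfrac12W'\de(\de-2)c^2\leq0.\qedhere
\]
\end{proof}

\subsection{Covariances}\label{sect:cov}

Give each node an arbitrary probability distribution on its three states, and write $\E_0$ for expectation under the product of these distributions. The \emph{twisted measure} $\PP$ is defined by
\[
\E[f]=\E_0[Wf]/\E_0[W].
\]
To use Lemma \ref{lem:negative}, we need a vector $h$ that satisfies its hypothesis in every state. We build one by revealing the nodes in order. We abbreviate $(x_1,\ldots,x_v)$ to $x_{\leq v}$, and $(x_1,\ldots,x_{v-1})$ to $x_{<v}$.

\begin{lemma}\label{lem:balance}
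Suppose all states have positive probability, and let $h_0$ be a function of $x_1$ with $\E[h_0]=0$. Then there are functions $h_v=h_v(x_{\leq v})$, for $1\leq v\leq n$, such that
\[
\E_0[h_v\mid x_{<v}]=0\quad\text{for all $v\geq1$,}\qquad\text{and}\qquad h_0+\sum_{v=1}^n\rho_vh_v=0\quad\text{in every state.}
\]
These functions do not depend on the choice of $p$.
\end{lemma}

\begin{proof}
Write $S_v=h_0+\sum_{u=1}^v\rho_uh_u$. We arrange inductively that $\E_0[WS_v\mid x_{\leq v}]=0$. For $v=0$ this is the hypothesis, and for $v=n$ it says that $S_n=0$. Given $h_0,\ldots,h_{v-1}$, put
\[
N=\E_0[WS_{v-1}\mid x_{\leq v}]\qquad\text{and}\qquad D=\E_0[W\rho_v\mid x_{\leq v}].
\]
Then $\E_0[N\mid x_{<v}]=0$ by induction, and $D$ depends only on $x_{<v}$ by Lemma \ref{lem:invariant}(i). So $h_v=-N/D$ has the required properties wherever $D>0$.

Now fix $x_{<v}$ with $D=0$. Note that $v\geq2$, as $\rho_1>0$. Insert the strands prescribed by $x_{<v}$, and regard each remaining node as a vertex of degree four. The component of $r$ in the resulting graph has an Euler tour, so the remaining strands can be chosen to make it a single loop. Since $D=0$, it follows that $v$ lies in another component. Now $W$ factorises over the components, and $S_{v-1}$ depends only on the nodes in the component of $r$. Thus $N$ is a constant multiple of a positive function of $x_v$. Its mean is zero, so $N=0$, and we may take $h_v=0$.
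\end{proof}

\begin{prop}\label{prop:cov}
If $g=g(x_1)$ and $f=f(x_2)$ take values in $[0,1]$, then $|\Cov(g,f)|\leq\PP(1\sim2)$ under the twisted measure.
\end{prop}

\begin{proof}
By continuity, we may assume that all states have positive probability. Apply Lemma \ref{lem:balance} to $h_0=g-\E[g]$, noting that $|h_0|\leq1$. By Lemma \ref{lem:negative}, $Q_x(h(x))\leq0$ for all $x$.

If $v\geq2$ and $u<v$, then neither $K_{uv}$ nor $h_u$ depends on $x_v$. Averaging over $x_v$ first therefore gives $\E_0[K_{uv}h_uh_v]=0$. Since the diagonal entries of $K$ are non-negative, it follows that
\[
\E_0[K_{22}h_2^2]\leq-\E_0[2K_{01}h_0h_1+K_{11}h_1^2].
\]
As node $1$ touches $A$, we have $K_{01}=W'\one[1\in I_{AB}]$ and $K_{11}=\de K_{01}$. Also, $2h_0h_1+\de h_1^2\geq-h_0^2/\de\geq-1/\de$. Hence
\[
\de\,\E_0\big[W'h_2^2\,\one[2\in I_{AB}]\big]\leq\de^{-1}\E_0\big[W'\one[1\in I_{AB}]\big].
\]
If $1\in I_{AB}$, then node $1$ touches the loop through $p$, so $1\sim2$. Using \eqref{eq:convert} and $\rho_1\leq\de$, we obtain
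\begin{equation}\label{eq:onecut}
\E\big[\rho_2h_2^2\,\one[2\in I_{AB}]\big]\leq\de^{-1}\PP(1\sim2).
\end{equation}

In any state with $\rho_2>0$, two of the four choices of $p$ put node $2$ in $I_{AB}$. Indeed, if just one strand of node $2$ lies on the root loop, take either leg of the other strand. If both do, then removing them divides the root loop into two arcs, and we take either leg bounding the arc that avoids $r$. Summing \eqref{eq:onecut} over the four choices of $p$ thus gives
\[
\E[\rho_2h_2^2]\leq2\de^{-1}\PP(1\sim2).
\]

Finally, put $f_0=f-\frac12$. For $v\neq2$, the function $W\rho_vf_0$ does not depend on $x_v$, so $\E[\rho_vh_vf_0]=0$. Therefore $\Cov(g,f)=\E[h_0f_0]=-\E[\rho_2h_2f_0]$. Since $\rho_2\leq\de\,\one[1\sim2]$, the Cauchy--Schwarz inequality gives
\[
\Cov(g,f)^2\leq\tfrac14\,\E[\rho_2]\,\E[\rho_2h_2^2]\leq\tfrac12\,\PP(1\sim2)^2.\qedhere
\]
\end{proof}

We now return to the random-cluster model. For edges $e,e'$ of a plane graph, let $C(e,e')$ be the event that an endpoint of $e$ is joined to an endpoint of $e'$ in $\om$, and also an endpoint of $e^*$ is joined to an endpoint of $(e')^*$ in $\om^*$.

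\begin{thm}\label{thm:cov}
Let $1\leq q\leq4$, and let $e,e'$ be distinct edges of a finite connected plane graph $H$ with arbitrary positive weights. Then
\[
|\Cov_{\phi_H}(\om_e,\om_{e'})|\leq\phi_H\big(C(e,e')\big).
\]
\end{thm}

\begin{proof}
We use the loop representation of Baxter, Kelland and Wu \cite{BKW}, with $\de=\sqrt q$. The medial graph of $H$ is a network with one node on each edge of $H$. Given $\om$, let the two strands run alongside each open edge, and across each closed edge. The loops are then the curves that separate the clusters of $\om$ from those of $\om^*$. By Euler's formula, there are $2k(\om)+|\om|-|V(H)|$ of them, so $W$ is proportional to $q^{k(\om)}\de^{|\om|}$.

At the node on an edge of weight $y$, give these two states probabilities in the ratio $y:\de$, and give the third state probability $0$. The twisted measure is then $\phi_H$. Each loop borders one cluster of $\om$ and one of $\om^*$, so $e\sim e'$ implies $C(e,e')$. Now apply Proposition \ref{prop:cov}.
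\end{proof}

\subsection{Infinite clusters}\label{sect:coex}

By Theorem \ref{thm:cov}, distant edges can remain correlated only if both $\om$ and $\om^*$ have large clusters. Sheffield's theorem \cite{Sheffield,DRT} says that, under an invariant measure for which increasing events are non-negatively correlated, they cannot both have a unique infinite cluster \emph{almost surely}. Our measure will not be known to be ergodic, so we must exclude positive probability as well.

\begin{prop}\label{prop:coex}
Let $\mu$ be a $\Z^2$-invariant measure with finite energy on the configurations of a planar lattice. Suppose increasing local events are non-negatively correlated whenever $\mu$ is conditioned on the states of finitely many edges. Then the event $\mathcal C$ that both $\om$ and $\om^*$ have an infinite cluster has probability $0$.
\end{prop}

\begin{proof}
We regard $\om$ and $\om^*$ as disjoint closed subsets of the plane, and allow paths to start and stop inside edges. Suppose $\mu(\mathcal C)>0$, and put $\ve=10^{-3}$. By martingale convergence, there is an event $S$, prescribing the states of finitely many edges, such that $\nu=\mu(\,\cdot\mid S)$ satisfies $\nu(\mathcal C)>1-\ve$.

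For $z\in\Z^2$, let $J_z(k,l)$ be the event that at most one component of $\om\cap\La_l(z)$ meets both $\La_k(z)$ and $\partial\La_l(z)$. By Theorem \ref{thm:BK}, $\mu(J_z(k,l))\to1$ as $l\to\infty$. Since $\mu$ is invariant and $\nu\leq\mu/\mu(S)$, we can choose integers $m$, then $L>m+1$, then $L'>4L$, so that for \emph{every} $z$ each of the events
\begin{equation}\label{eq:three}
\{\text{an infinite cluster of $\om$ meets $\La_m(z)$}\},\qquad J_z(m+1,L),\qquad J_z(4L,L')
\end{equation}
has $\nu$-probability at least $1-\ve$.

For large $n$, let $T$ be the closed triangle with corners $(0,0)$, $(n,0)$ and $(0,n)$, and number its sides $1,2,3$. The points $z$ with $\La_L(z)\subseteq T$ form a smaller triangle $T'$ with integer corners. For $z\in T'\cap\Z^2$, let $A_j(z)$ be the increasing local event that $\La_m(z)$ is joined to side $j$ by a path in $\om\cap T$. By \eqref{eq:three}, one of the three events $A_j(z)$ occurs with probability at least $1-\ve$.

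If $z\in\partial T'$, we can say more. There is an integer point $z'\in\La_{3L}(z)$ for which $\La_m(z')$ is disjoint from $T$. With probability at least $1-3\ve$, infinite clusters meet $\La_m(z)$ and $\La_m(z')$, and $J_z(4L,L')$ occurs. The two boxes are then joined inside $\La_{L'}(z)$. Stopping this path when it first meets $\partial T$, we see that $A_j(z)$ occurs for some side $j$ that meets $\La_{L'}(z)$.

The complements of the events $A_j(z)$ are decreasing, so the probability of their intersection is at least the product of their probabilities. We may therefore give each $z\in T'\cap\Z^2$ a colour $j$ such that
\[
\nu(A_j(z))\geq1-(3\ve)^{1/3},
\]
and such that side $j$ meets $\La_{L'}(z)$ if $z\in\partial T'$. For large $n$, an integer point in the middle of the $j$th side of $T'$ has colour $j$, and the boundary arc between the $i$th and $j$th such points carries only the colours $i$ and $j$. Apply Sperner's lemma to the standard triangulation of $T'$, with these three points as corners. It yields points $z_1,z_2,z_3$ of colours $1,2,3$, all in $\La_1(z_1)$.

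Let $Y$ be the event that some component of $\om\cap T$ meets all three sides of $T$. It occurs if $A_1(z_1)$, $A_2(z_2)$, $A_3(z_3)$ and $J_{z_1}(m+1,L)$ all do. So
\[
\nu(Y)\geq1-3(3\ve)^{1/3}-\ve>\tfrac12
\]
for all large $n$. The same argument applies to $\om^*$. With positive probability, then, $T$ contains two disjoint connected polygonal sets, each meeting all three sides. Place a point just outside each side, and join it to both sets and to a further point far from $T$. Contracting the two sets gives a plane drawing of $K_{3,3}$, a contradiction.
\end{proof}

\subsection{Uniqueness}\label{sect:unique}

If the free and wired measures differ, we will obtain a contradiction from an invariant measure lying strictly between them. This measure must be a limit of measures on plane graphs, so that Theorem \ref{thm:cov} applies. Cylinders provide both planarity and invariance.

\begin{lemma}\label{lem:cylinder}
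Let $e$ be an edge of a planar lattice $G$, and suppose $\phi^0_w(\om_e)<d<\phi^1_w(\om_e)$. Then there are numbers $t_j\to1$, finite connected plane graphs $H_j$ with weights $t_jw$, and a $\Z^2$-invariant measure $\mu$ on the configurations of $G$, such that
\begin{itemize}
\item[(i)] for large $j$, the vertices, edges and faces of $G$ in any given bounded region are also those of $H_j$,
\item[(ii)] $\phi_{H_j}\to\mu$ on local events,
\item[(iii)] $\mu(\om_e)=d$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G^N$ be the quotient of $G$ by the translation $(N,0)$. It is drawn on a cylinder, so its finite subgraphs are plane graphs. With weights $tw$, their random-cluster measures increase to a measure $\psi_{N,t}$. This limit does not depend on the exhaustion, so it is invariant under the action of $\Z^2$.

We claim that $\psi_{N,t}(\om_e)$ is continuous in $t\in[\frac12,2]$. Let $C_M$ be the subgraph of $G^N$ induced by the vertices of height between $-M$ and $M$. For $M'>M$, Lemma \ref{lem:screen} and Proposition \ref{prop:finite}(iii) give
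\[
0\leq\phi_{C_{M'}}(\om_e)-\phi_{C_M}(\om_e)\leq\phi_{C_{M'}}(\text{an endpoint of $e$ is joined to a vertex outside $C_M$}).
\]
Both above and below $e$, there are linearly many (in $M$) disjoint edge cuts, of size bounded in terms of $N$, that such a path must cross. By Proposition \ref{prop:finite}(i), each cut is entirely closed with conditional probability bounded below. So the right-hand side tends to $0$ as $M\to\infty$, uniformly in $M'$ and $t$. This proves the claim.

If $t<1$, choose $t<t'<1$ as in Proposition \ref{prop:infinite}(iii). Any fixed box embeds in $G^N$ for large $N$, so comparison of boundary conditions gives
\[
\limsup_{N\to\infty}\psi_{N,t}(\om_e)\leq\phi^1_{tw}(\om_e)\leq\phi^1_{t'w}(\om_e)=\phi^0_{t'w}(\om_e)\leq\phi^0_w(\om_e)<d.
\]
Similarly, $\liminf_N\psi_{N,t}(\om_e)>d$ if $t>1$. By the intermediate value theorem, there are $N_j\to\infty$ and $t_j\to1$ with $\psi_{N_j,t_j}(\om_e)=d$. Lift these measures to $G$, and pass to a weakly convergent subsequence. The limit $\mu$ is invariant and satisfies (iii). Taking $H_j$ to be a sufficiently large finite connected subgraph of $G^{N_j}$ gives (i) and (ii).
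\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $1\leq q\leq4$. Then $\phi^0_w=\phi^1_w$ for every planar lattice $G$ and all positive $\Z^2$-invariant weights $w$.
\end{thm}

\begin{proof}
If not, there is an edge $e$ for which $d_0=\phi^0_w(\om_e)$ is less than $d_1=\phi^1_w(\om_e)$. Fix $d_0<d<d_1$, and let $\mu$ and $H_j$ be as in Lemma \ref{lem:cylinder}. Parts (i) and (ii) of Proposition \ref{prop:finite} show, on passing to the limit, that $\mu$ satisfies the hypotheses of Proposition \ref{prop:coex}. So $\mu(\mathcal C)=0$.

Let $R_n$ be the local event that an endpoint of $e$ is joined in $\om$, and an endpoint of $e^*$ in $\om^*$, to the complement of $\La_n$. If $z\in\Z^2$ is large in terms of $n$, and $j$ is large in terms of $z$, then $C(e,e+z)\subseteq R_n$ in $H_j$. So Theorem \ref{thm:cov} gives
\[
\limsup_{z\to\infty}|\Cov_\mu(\om_e,\om_{e+z})|\leq\lim_{n\to\infty}\mu(R_n)\leq\mu(\mathcal C)=0.
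\]
The average of $\om_{e+z}$ over $z\in\La_n\cap\Z^2$ therefore converges to $d$ in $L^2(\mu)$. It follows that
\begin{equation}\label{eq:constant}
\mu(\om_e\one_I)=d\,\mu(I)\qquad\text{for every $\Z^2$-invariant event $I$.}
\end{equation}

Let $I_0$ be the event that $\om$ has no infinite cluster. Take $n<M$, with $e$ contained in $\La_n$. Let $U$ be the set of vertices whose clusters have all their vertices in $\La_M$, and let $E_{n,M}$ be the event that $U$ contains every vertex in $\La_n$. Since $U$ is determined by finitely many edges, Lemma \ref{lem:screen} passes from $H_j$ to $\mu$. On $E_{n,M}$ we have $\phi_{G[U]}(\om_e)\leq d_0$, and so
\[
\mu(\om_e\one_{E_{n,M}})\leq d_0\,\mu(E_{n,M}).
\]
Letting $M\to\infty$ and then $n\to\infty$ gives $\mu(\om_e\one_{I_0})\leq d_0\,\mu(I_0)$. As $d>d_0$, equation \eqref{eq:constant} forces $\mu(I_0)=0$.

Let $I_1$ be the event that $\om^*$ has no infinite cluster. By Propositions \ref{prop:finite}(iv) and \ref{prop:infinite}(ii), the same argument in the dual graphs gives $\mu((1-\om_e)\one_{I_1})\leq(1-d_1)\mu(I_1)$. As $d<d_1$, we obtain $\mu(I_1)=0$. But then $\mu(\mathcal C)=1$, a contradiction.
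\end{proof}

\begin{rem}
Sections \ref{sect:coex} and \ref{sect:unique} use $q\leq4$ only through Theorem \ref{thm:cov}. In view of \cite{DGHMT}, that inequality must therefore fail for every $q>4$, even if its right-hand side is multiplied by a constant depending on $q$.
\end{rem}

\subsection{Applications}\label{sect:app}

From now on, $G$ is a planar lattice, $1\leq q\leq4$, and $\phi_w$ denotes the measure $\phi^0_w=\phi^1_w$. For integer $q\geq2$, positive periodic couplings $J_e$ and $\beta>0$, the \emph{Potts model} gives a $q$-colouring of the vertices of a finite graph the weight $\prod e^{\beta J_e}$, the product being over the monochromatic edges. Its partition function is that of the random-cluster model with $w_e=e^{\beta J_e}-1$. The \emph{free state} on $G$ is obtained by colouring the clusters of $\phi^0_w$ uniformly and independently. The $i$th \emph{ordered state} is obtained in the same way from $\phi^1_w$, except that infinite clusters receive colour $i$ \cite[Section 4.6]{Grimmett}.

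\begin{thm}\label{thm:latent}
The free energy $F$ is a continuously differentiable function of the weights. In particular, for $q\in\{2,3,4\}$ the Potts model on $G$ has no latent heat. Moreover, at every temperature its free state is the average of its $q$ ordered states.
\end{thm}

\begin{proof}
By Theorem \ref{thm:main}, $\phi_w(\om_e)$ is both an increasing and a decreasing limit of continuous functions of $w$, so it is continuous. The derivative of $(2n)^{-2}\log Z_{G_n}$ with respect to the logarithm of the weight on the orbit of $e$ is $(2n)^{-2}\sum_z\phi_{G_n}(\om_{e+z})$, summed over the translates of $e$ in $G_n$. This converges boundedly to $\phi_w(\om_e)$, by Proposition \ref{prop:finite}(iii). Integrating, we see that $\phi_w(\om_e)$ is the corresponding partial derivative of $F$. The last assertion follows from Theorems \ref{thm:BK} and \ref{thm:main}, by conditioning on the colour of the infinite cluster if there is one.
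\end{proof}

Next we consider the correlation length. Fix $w$, and let $t_c$ be the supremum of those $t$ for which $\phi_{tw}$ has no infinite cluster. Comparison with independent percolation gives $0<t_c<\infty$. Let $A_n$ be the event that an open path joins a vertex in $\La_n$ to a vertex outside $\La_{2n}$. The next proof transfers exponential decay from infinite to finite volume, in the spirit of Alexander \cite{Alexander}.

\begin{thm}\label{thm:length}
We have $\limsup_{n\to\infty}\frac1n\log\phi_{t_cw}(A_n)=0$. Thus, critical connection probabilities do not decay exponentially, even under the free measure.
\end{thm}

\begin{proof}
Write $\phi=\phi_{t_cw}$, and suppose $\phi(A_n)\leq e^{-cn}$ for some $c>0$ and all large $n$. Then $\phi$ has no infinite cluster. Since $\phi$ is the wired limit, the probability that a given vertex is joined to the boundary of a large wired box tends to $0$.

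Let $\psi_n$ be the wired measure on $G_{7n}$. Of the $O(n)$ edges meeting $\partial\La_{4n}$, call one \emph{bad} if it is open and its cluster has diameter at least $n$. Condition on the edges with an endpoint in $\La_{2n}$, which determine $A_n$. By comparison of boundary conditions, each edge is bad with conditional probability $o(1)$, uniformly. So there are numbers $b_n=o(n)$ such that, with conditional probability at least $\frac12$, at most $b_n$ edges are bad.

On this event, close the bad edges. This map preserves $A_n$, changes probabilities by a factor of at most $e^{o(n)}$, and has fibres of size at most $e^{o(n)}$. In its image, no vertex in $\La_{3n}$ is joined to a vertex outside $\La_{6n}$. By Lemma \ref{lem:screen}, the probability that this happens together with $A_n$ is at most $\phi(A_n)$. Hence $\psi_n(A_n)\leq e^{o(n)-cn}\to0$.

Given $\eta>0$, fix a large $n$ with $\psi_n(A_n)<\eta$. This inequality persists for some $t>t_c$. Under $\phi_{tw}$, the event $A_n$ then has probability less than $\eta$, whatever the states of the edges outside $G_{7n}$. An infinite cluster would give an infinite self-avoiding path $z_1,z_2,\ldots$ in $\Z^2$, with diagonal steps allowed, such that the translate of $A_n$ by each $nz_i$ occurs. Any $k$ of these points include $k/31^2$ whose boxes $\La_{7n}(nz_i)$ are disjoint. So such a path of $k$ points starts at a given point with probability at most $8^k\eta^{k/961}$. For small $\eta$ this tends to $0$, contradicting $t>t_c$.
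\end{proof}

Our last application decides the alternative left open by the following result.

\begin{thm}[Duminil-Copin and Tassion \cite{DT}]\label{thm:DT}
Suppose $G$ is invariant under rotation by $\pi/2$ and reflection in the coordinate axes, and that all weights are equal. For any $q\geq1$, one of the following holds at the critical point:
\begin{itemize}
\item[(i)] the free and wired measures differ;
\item[(ii)] for each $\lambda>0$ there is $c>0$ such that, for all large $n$ and all boundary conditions on $[-n,(\lambda+1)n]\times[-n,2n]$, the rectangle $[0,\lambda n]\times[0,n]$ has an open horizontal crossing with probability between $c$ and $1-c$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:sym}
Let $G$ be as in Theorem \ref{thm:DT}, and let $1\leq q\leq4$. Then alternative \emph{(ii)} holds, and the critical wired measure has no infinite cluster. In particular, the three- and four-state Potts models on $G$ have zero spontaneous magnetisation at the critical temperature.
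\end{cor}

\begin{proof}
Theorem \ref{thm:main} excludes (i). The upper bounds in (ii) are lower bounds for dual crossings. By Proposition \ref{prop:finite}(ii), they give a dual circuit in each of a sequence of well-separated annuli, with conditional probability bounded below. So there is no infinite cluster, and the ordered states all coincide.
\end{proof}

\begin{rem}
Corollary \ref{cor:sym} covers the square-octagon lattice and its dual, for example. We have not proved that the critical magnetisation vanishes without the symmetry hypothesis. For an arbitrary planar lattice, Theorem \ref{thm:main}, Proposition \ref{prop:coex} and ergodicity do show that the wired measures of $(G,w)$ and $(G^*,q/w)$ never both have an infinite cluster.
\end{rem}

\end{document}
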